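\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\1}{\mathbf{1}}

\begin{document}

\title{Cube-root fluctuations from the 2D KPZ equation on cylinders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the dimensional crossover for the two dimensional KPZ equation on a cylinder, with spatially smooth noise and any fixed coupling constant. The height fluctuates as in the plane until the correlation length reaches the width, and with the one dimensional exponent $1/3$ afterwards. The result is uniform in the width.

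\bigskip
\noindent\textsc{MSC 2020:} 60H15, 60K37, 82B44.

\medskip
\noindent\textsc{Keywords:} KPZ equation, directed polymer, fluctuation exponent, dimensional crossover.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Main result}
Fix $\beta>0$. This paper concerns the KPZ equation on a cylinder of width $L\in[1,\infty]$,
\begin{equation}\label{e.kpz}
\partial_t h_L=\tfrac12\Delta h_L+\tfrac\beta2|\nabla h_L|^2+V(t,z),\qquad h_L(0,\cdot)\equiv0,\qquad z\in\R\times(\R/L\Z),
\end{equation}
where $L=\infty$ means the plane. The forcing is $V(t,z)=\int\varphi(z-y)\dot W(t,y)dy$, with $\dot W$ a spacetime white noise on the cylinder. The mollifier $0\le\varphi\in C_c^\infty(\R^2)$ has integral one and vanishes for $|z|\ge\frac12$. Set
\[
\sigma_L(t)=\big(1+\Var[h_L(t,0)]\big)^{1/2},\qquad t_L=\inf\{t\ge1:\ t\,\sigma_\infty(t)\ge L^2\}.
\]
KPZ scaling predicts the correlation length $\sqrt{t\sigma_\infty(t)}$ in the plane, so $t_L$ is the time at which the surface should start to feel the width.

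\begin{theorem}\label{t.main}
For every $\beta>0$, the following hold as $t\to\infty$, uniformly in $L\ge1$.
\begin{enumerate}
\item[(i)] The height fluctuations satisfy
\[
\sigma_L(t)=t^{o(1)}\times\begin{cases}\sigma_\infty(t),& t\le t_L,\\ \sigma_\infty(t_L)\,(t/t_L)^{1/3},& t\ge t_L.\end{cases}
\]
\item[(ii)] If $t\ge t_L$, then uniformly in $L\le x\le L(t/t_L)^{2/3}$,
\[
1+\Var[h_L(t,xe_1)-h_L(t,0)]=t^{o(1)}\,\sigma_\infty(t_L)^2\,\frac xL .
\]
\end{enumerate}
In particular, $\Var[h_L(t,0)]=t^{2/3+o(1)}$ for each fixed $L<\infty$, and more generally for $L=t^{o(1)}$.
\end{theorem}

Nothing is assumed about the planar equation. If it has a growth exponent, $\sigma_\infty(t)=t^{\chi_2+o(1)}$, then (i) describes a passage from $t^{\chi_2}$ to $t^{1/3}$ at time $L^{2/(1+\chi_2)+o(1)}$. Carrasco and Oliveira \cite{CO24,CO26} found this crossover in simulations of growth on rectangular substrates.

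Most of what is known about fluctuations in two dimensions requires a coupling that vanishes logarithmically with the scale. After the tightness result of \cite{CD20}, the Edwards--Wilkinson limit was obtained by Gu \cite{Gu20} for small coupling and by Caravenna, Sun and Zygouras \cite{CSZ20} in the whole subcritical range. The critical window produces the stochastic heat flow \cite{CSZ23} and the critical KPZ process \cite{BCC26}. At fixed coupling, the order of the polymer free energy at high temperature is known \cite{BN26}. We know of no earlier determination of a fluctuation exponent for the isotropic two dimensional equation at fixed coupling on an unbounded domain.

In one dimension, the exponent $1/3$ for white noise is due to \cite{BQS11}, and the exact distribution to \cite{ACQ11}. For smooth noise, non-matching bounds appear in \cite{BTV08,Mej04}. According to the introduction of \cite{Gro26}, preliminary preprints of Armstrong and of Bou-Rabee, Yang and Zhang from December 2026 report convergence to the directed landscape for planar first- and last-passage percolation, under assumptions on the weights. All these models have a planar spacetime, so that two paths which exchange order must meet. This fails on a cylinder, and the main task here is to prove the lower bound without it.

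The theorem has two limitations. It does not identify the growth of $\sigma_\infty$, which remains the central problem. It also determines exponents only, and gives no limit law.

\subsection{Connection to directed polymers and heuristics}
We extend $V$ periodically to $\R^2$. For spacetime points $p=(n,z)$ and $q=(n+k,z')$, let $Z(p,q)$ be the fundamental solution on $\R^2$ of the It\^o equation $\partial_tu=\frac12\Delta u+\beta Vu$. By the Feynman--Kac formula,
\[
Z(p,q)=\frac{e^{-|z-z'|^2/2k}}{2\pi k}\,\E_B\Big[\exp\Big(\beta\int_n^{n+k}V(t,B_t)dt-\tfrac12\beta^2k\int\varphi^2\Big)\Big],
\]
with $B$ a Brownian bridge from $p$ to $q$. Weighting paths by this exponential defines the \emph{polymer} from $p$ to $q$. The polymer with a free endpoint is defined in the same way. Write
\begin{gather*}
H=\log Z,\qquad \Lambda(p,q)=H(p,q)+\frac{|z-z'|^2}{2k},\\
F_T(x)=\log\int_{\R^2}Z((0,xe_1),(T,z))dz.
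\end{gather*}
We call $|z-z'|^2/2k$ the kinetic term. By the Hopf--Cole transformation and time reversal, the process $x\mapsto\beta h_L(T,xe_1)$ has the law of $F_T$ plus a constant. The joint law of the variables $\Lambda(p,q)$ is invariant under the shears $(n,z)\mapsto(n,z+z_0+nv)$. In particular, $\Lambda(p,q)$ has the law of $\Lambda_k:=\Lambda((0,0),(k,0))$.

Suppose that $L$ is fixed and that $\Lambda_k$ fluctuates like $k^\chi$, so that polymers wander by $k^{(1+\chi)/2}$. Let $\Gamma_x=F_T(x)-F_T(0)$. We let the sources $0$ and $x$ compete, the second with a handicap $c$. The expected value of the winner, as a function of $c$, determines the law of $\Gamma_x$. At each time the cylinder splits into the territories of the two sources, and this splitting depends only on the past. We may therefore cut the noise between the territories, move the right part by $w$, and fill the gap with independent noise. The result is again a white noise, now with sources at $0$ and $x+w$.

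The winning path stays in its own territory unless $\Gamma_x$ is very close to $c$, so the operation loses almost nothing. Take $w=\ell^{(1+\chi)/2}$. When $|\Gamma_x-c|\lesssim\ell^\chi$, a nearly optimal path touches the cut, and a detour of duration $\ell$ into the new strip should gain $\ell^\chi$. Integrating over $c$ gives
\[
\E[\Gamma_{x+w}^2]-\E[\Gamma_x^2]\gtrsim\ell^{2\chi}.
\]
The right side does not depend on $x$, so $\E[\Gamma_x^2]$ grows at least linearly. This forces $\chi\ge1/3$.

The difficulty is that the touching point is selected by the noise. The paths near it may be so good that no detour can compete. Our remedy is to try many values of $\ell$ which use disjoint intervals of time. There are only polynomially many candidate points, and none of them is exceptional on half of these scales.

\subsection{Notation}
\begin{enumerate}
\item We work along a sequence of integers $N\to\infty$, and $L$ may depend on $N$. A quantity is \emph{negligible} if it is $O(N^{-A})$ for every $A$. An event is \emph{overwhelming} if its complement has negligible probability.
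\item $X\prec Y$ means that, for some deterministic $K=N^{o(1)}$, the event $|X|\le KY$ is overwhelming, uniformly in the parameters. Equivalently, $|X|\le N^\eps Y$ is overwhelming for each $\eps>0$. This is preserved under polynomially many unions.
\item For $k,T\le N^2$, the variables $H$ and $F_T$ are $CN$-Lipschitz functions of $W$. They therefore have Gaussian tails and polynomially bounded moments, so negligible events can be ignored in their expectations.
\item Times are integers in $[0,N^2]$. Positions satisfy $|z|\le N^5$, and prescribed endpoints of polymers satisfy $|z|\le N^4$. Random positions are rounded to the \emph{lattice} $N^{-100}\Z^2$, which Lemma~\ref{l.basic} allows.
\item The \emph{abscissa} of $z$ is its first coordinate $z_1$. For a path $X$, the symbol $X_n$ denotes both its position and the spacetime point $(n,X_n)$.
\end{enumerate}

\section{Sketch of the proof}

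It suffices to show that any sequence of parameters with $t\to\infty$ has a subsequence along which the theorem holds. The variable $F_t-F_{\lfloor t\rfloor}$ is bounded in $L^2$: its exponential has mean one, and Jensen's inequality bounds it below by a conditionally Gaussian variable of bounded mean and variance. So we take $t=N$. We may also assume that $\log L/\log N\to\lambda\in[0,\infty]$.

\subsection{The exponent profile}
Let $m_k$ be the median of $\Lambda_k$. For $u\in[0,2]$, define
\[
\chi(u)=\min\{a\ge0:\ \Lambda_k-m_k\prec N^a\text{ uniformly in }k\le N^u\},\qquad \xi(u)=\tfrac12(u+\chi(u)).
\]
We pass to a subsequence along which
\[
\inf\{a\ge0:\ \max_{k\le N^u}\Pb[|\Lambda_k-m_k|>N^a]\le N^{-A}\}
\]
converges for all rational $u$ and all integers $A$. Since $\chi$ is continuous by Lemma~\ref{l.apriori}, it is then unchanged along further subsequences.

A sequence of lattice points $(X_n)$ is a \emph{geodesic} if
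\[
H(X_i,X_k)\le H(X_i,X_j)+H(X_j,X_k)+\log^2N\qquad\text{for all }i<j<k.
\]
The next two lemmas are proved in Appendix~\ref{s.aux}.

\begin{lemma}\label{l.basic}
The following hold on an overwhelming event.
\begin{enumerate}
\item[(a)] Moving $p,q$ by at most $N^{-100}$ changes $H(p,q)$ by at most $N^{-40}$. Moreover,
\begin{equation}\label{e.super}
H(p,q)+H(q,r)\le H(p,r)+C\log N,
\end{equation}
and $H((0,xe_1),(T,z))\le F_T(x)+C\log N$.
\item[(b)] Each polymer with lattice endpoints, or with a free endpoint, gives all but negligible mass to \emph{typical} paths. These form a geodesic at integer times and stay within $\log^2N$ of their linear interpolation. In the free case they also satisfy $H(X_0,X_T)\ge F_T(x)-\log^2N$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{l.apriori}
\begin{enumerate}
\item[(a)] $\chi(0)=0$, and $0\le\chi(v)-\chi(u)\le\frac12(v-u)$ for $u\le v$. Thus the slopes of $\xi$ lie in $[\frac12,\frac34]$.
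\item[(b)] All geodesics satisfy $X_j-X_i-\bar v(j-i)\prec N^{\xi(u)}$ for $|j-i|\le N^u$, where $\bar v$ is the mean velocity of the geodesic.
\item[(c)] Moving $p,q$ by at most $N^{\xi(u)}$ changes $\Lambda(p,q)$ by $\prec N^{\chi(u)}$.
\item[(d)] Let $T=N^{v+o(1)}$ and $u\le v$. Then $F_T(x)-m_T\prec N^{\chi(v)}$. Typical free paths satisfy $X_j-X_i\prec N^{\xi(u)}$ for $|j-i|\le N^u$. Also $\Gamma_x\prec N^{\chi(u)}$ for $|x|\le N^{\xi(u)}$.
\end{enumerate}
\end{lemma}

\subsection{The three main steps}
Let $u_L$ be the first $u$ with $\xi(u)\ge\lambda$, and $u_L=2$ if there is none.

\begin{proposition}\label{p.var}
If $T=N^{v+o(1)}$ with $0\le v<2$, then $1+\Var[F_T(0)]=N^{2\chi(v)+o(1)}$. If also $v>u_L$, then $\chi(v)>\chi(u_L)$.
\end{proposition}

When $u_L<1$, we introduce \emph{crossover units}. Times, heights (that is, $H,\Lambda,F,m_k$) and lengths are divided respectively by
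\[
t_*=\lfloor N^{u_L}\rfloor,\qquad h_*=N^{\chi(u_L)},\qquad\sqrt{t_*h_*}=LN^{o(1)} .
\]
The kinetic term keeps its form, the width becomes $N^{o(1)}$, and integer times are the old multiples of $t_*$. In these units, $\chi(u)$ and $\xi(u)$ stand for $\chi(u_L+u)-\chi(u_L)$ and $\xi(u_L+u)-\lambda$, where $0\le u<2-u_L$. Lemma~\ref{l.apriori} then holds as stated. In either system of units, we write $u(a)=\min\{u:\chi(u)=a\}$. This function is strictly increasing and left continuous. Let $D_T(x)=\E[\Gamma_x^2]$.

\begin{proposition}\label{p.upper}
In crossover units, $\Gamma_x\prec\sqrt x$ for $1\le x\le T$, and $\chi(v)\le v/3$.
\end{proposition}

\begin{proposition}\label{p.lower}
In crossover units, let $a>0$, $u=u(a)$ and $0<\gamma\le a/5$, with $u+4\gamma<2-u_L$. Set $T=\lfloor N^{u+4\gamma}\rfloor$. For every small $\delta>0$ there is $w=N^{\xi(u)+\delta/30+o(1)}$ such that, for large $N$,
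\[
D_T(x+w)-D_T(x)\ge N^{2a-C\delta}\qquad\text{for all }w\le x\le N^{\xi(u+\gamma)},
\]
where $C$ is an absolute constant.
\end{proposition}

\subsection{Two tools}
Let $\Phi$ be the logarithm of the total weight of a deterministic set of paths of positive Wiener measure. It is a convex function of the noise. Ehrhard's inequality \cite{Ehr83}, in the form of \cite[Lemma 2.2]{Val}, states that a convex function of a Gaussian vector satisfies
\begin{equation}\label{e.ehr}
\Phi\stackrel{\text{law}}{=}f(\zeta),\qquad \zeta\sim N(0,1),\quad f\text{ convex and nondecreasing}.
\end{equation}
This applies to our $\Phi$, since its conditional expectations given finitely many coordinates of $W$ are convex and converge in $L^2$.

The second tool is elementary. Set
\[
\M_c=\max\{F_T(0),F_T(x)-c\},\qquad \Psi_x(c)=\E[\M_c]=\E[F_T(0)]+\E[(\Gamma_x-c)_+].
\]
Since $\E[\Gamma_x]=0$, for even $\nu\ge2$ we have
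\begin{equation}\label{e.id}
\E[\Gamma_{x'}^\nu]-\E[\Gamma_x^\nu]=\nu(\nu-1)\int_\R c^{\nu-2}\big(\Psi_{x'}(c)-\Psi_x(c)\big)dc .
\end{equation}
The contribution of $|c|>N^2$ is negligible.

\subsection{Discussion and remarks}
\subsubsection*{Origin of the ingredients}
The boundary between the territories is a competition interface in the sense of \cite{FP05}. Reassigning independent randomness during an exploration is a standard coupling device, see for instance \cite{BS96}. We claim no priority for cutting along the interface, or for the upper bound of Proposition~\ref{p.upper} that results from it. The balance between $\xi$ and $\chi$ in Lemma~\ref{l.apriori} follows \cite{NP95,Cha13}. The covariance bound in Section~\ref{s.var} is a mesoscopic form of the argument of Wehr and Aizenman \cite{WA90}.

\subsubsection*{The role of planarity}
In a planar model at zero temperature, inserting a column at the interface loses nothing, so any positive gain is useful. On a cylinder the territories interleave, and loss and gain have the same order when $w$ is comparable to the width. This is why Proposition~\ref{p.lower} needs a gain of the correct order on a much larger scale.

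\section{Good blocks and the variance}\label{s.good}

\subsection{Good blocks}
Fix $a>0$, let $u=u(a)<2$, and take $\delta>0$ small. Set
\[
\eta=\delta/30,\qquad J=\lceil48/\delta\rceil,\qquad w=N^{\xi(u)+\eta}.
\]
By left continuity, we can choose $0<a_0<\dots<a_J=a$ so that $u_j:=u(a_j)\ge u-\eta$. Then $a_0\ge a-\eta$. Fix $\theta>0$ smaller than $\eta$ and than every $(a_j-a_{j-1})/4$. For $1\le j\le J$, choose integers
\[
k_j=N^{u_{j-1}+o(1)},\qquad \ell_j=N^{u_j-\theta+o(1)}\in k_j\Z .
\]
Write $\Lambda_{\ell_j}\stackrel{\text{law}}{=}f(\zeta)$ as in \eqref{e.ehr}, and put
\[
A_j^\circ=f(\sqrt{2\delta\log N})-f(0),\qquad A_j=\max\{A_j^\circ,N^{(a_{j-1}+a_j)/2}\}.
\]
We drop the index $j$ when it is fixed. Convexity of $f$ gives
\begin{equation}\label{e.quant}
\Pb[|\Lambda_\ell-m_\ell|>A]\le N^{-\delta},\qquad \Pb[\Lambda_\ell\ge m_\ell+A^\circ]\ge N^{-2\delta}.
\end{equation}
The block $[n,n+\ell]$ with center $z$ is \emph{good} if
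\begin{equation}\label{e.good}
|\Lambda(p,q)-m_\ell|\le2A,\qquad \Lambda(p,r)+\Lambda(r,q)\le m_\ell+2A
\end{equation}
for all $p,q,r$ with positions within $w$ of $z$. Here $p$ is at time $n$, $q$ is at time $n+\ell$, and $r$ is at an intermediate time in $n+k\Z$.

\begin{lemma}\label{l.block}
For large $N$, the following hold.
\begin{enumerate}
\item[(a)] A given block is good with probability at least $1-N^{-\delta/2}$.
\item[(b)] $A=A^\circ\prec N^a$.
\item[(c)] For each $M\ge1$ there is a deterministic $\rho$, with $\sqrt{\ell A}\le\rho\prec N^{\xi(u)}$, that has the following property. For $p=(n,z)$ and $q=(n+\ell,z')$, let $B(p,q)$ be the event that the paths staying within $\rho$ of the segment $pq$ contribute at least
\[
\exp\big(m_\ell+M\rho^2/\ell-|z-z'|^2/2\ell\big)
\]
to $Z(p,q)$. Then $\Pb[B(p,q)]\ge N^{-C_M\delta}$, where $C_M$ depends only on $M$.
\end{enumerate}
\end{lemma}

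\begin{proof}
(a) By independence and shear invariance, $\Lambda(p,r)+\Lambda(r,q)$ has the same law as when all three positions are $0$. By \eqref{e.super} and \eqref{e.quant}, it exceeds $m_\ell+A+C\log N$ with probability at most $2N^{-\delta}$. We take a union bound over a net of spacing $N^{\xi(u_{j-1})}$. This involves at most $CN^{13\eta}$ triples, and $13\eta<\delta/2$. Lemma~\ref{l.apriori}(c) extends the bounds to all points, with an error $\prec N^{a_{j-1}}$, which is $o(A)$.

(b) Suppose that $A^\circ<N^{(a_{j-1}+a_j)/2}$ along a subsequence. Let $n\le N^{u_j}$. Divide $[0,n]$ into at most $N^{\theta+o(1)}$ blocks of length $\ell$ with center $0$, and a shorter remainder. The blocks are independent and $\theta<\delta/4$, so on an overwhelming event at most $\log N$ of them are not good.

We bound $\Lambda_n$ from above by splitting a geodesic at the ends of the blocks. By Lemma~\ref{l.apriori}(b), it stays within $w$ of $0$. We bound $\Lambda_n$ from below by applying \eqref{e.super} along the time axis. Both bounds show that $\Lambda_n$ differs from the sum of the medians of the pieces by
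\[
\prec N^\theta A+N^{\chi(u_j-\theta)} .
\]
Both exponents are smaller than $a_j$, the second because $u_j=u(a_j)$. The same bound then holds for $\Lambda_n-m_n$, contradicting $\chi(u_j)=a_j$. So $A=A^\circ$, and $A^\circ\prec N^a$ follows from \eqref{e.quant}.

(c) By shear invariance we take $n=0$ and $z=z'=0$. Let $\rho_i=2^{i+1}\sqrt{\ell A}$ for $i\ge0$. Consider the paths that oscillate by at most $\rho_0$ between consecutive multiples of $k$. Let $e^{\Phi_i}$ be the weight of those whose largest distance from $0$ at multiples of $k$ lies in $(\rho_{i-1},\rho_i]$, or in $[0,\rho_0]$ if $i=0$.

By Lemmas~\ref{l.basic} and \ref{l.apriori}(b), on an overwhelming event half of the total weight is carried by $O(\log N)$ deterministic indices, all with $\rho_i\prec N^{\xi(u)}$. By (b) and \eqref{e.quant}, one of these indices satisfies
\[
\Pb[\Phi_i\ge m_\ell+A/2]\ge N^{-3\delta}.
\]
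The median of $\Phi_0$ is at most $m_\ell$. For $i\ge1$, passing at distance $\rho_{i-1}$ or more has a kinetic cost of at least $2\rho_{i-1}^2/\ell$. So on a good block,
\[
\Phi_i\le m_\ell+2A-2\rho_{i-1}^2/\ell+C\log N\le m_\ell-\rho_{i-1}^2/\ell .
\]
Write $\Phi_i\stackrel{\text{law}}{=}f_i(\zeta)$ and $s=\sqrt{6\delta\log N}$. In both cases, $f_i(s)\ge m_\ell$ and $f_i(s)-f_i(0)\ge\rho_i^2/8\ell$. With $\rho=2\rho_i$, convexity gives
\[
f_i((32M+1)s)\ge m_\ell+M\rho^2/\ell .
\]
The claim follows with $C_M=4(32M+1)^2$.
\end{proof}

Given a time $\tau$ and a scale $j$, define
\begin{equation}\label{e.times}
t_i=\tau-k-(3-i)\ell\quad(0\le i\le3),\qquad t_4=\tau+k,\qquad t_5=t_4+\ell .
\end{equation}
The scale $j$ is \emph{good at $(\tau,z)$} if the blocks $[t_0,t_1]$, $[t_1,t_2]$, $[t_2,t_3]$ and $[t_4,t_5]$ are good, with center the point of $\Z^2$ nearest to $z$. On the short interval $[t_3,t_4]$ we will only use the definition of $\chi$. It shows that there all deviations of $\Lambda$ from its median are $\prec N^{a_{j-1}}$, hence $o(A)$.

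\begin{lemma}\label{l.scales}
With probability $1-O(N^{-4})$, more than half of the scales are good at every $(\tau,z)$ with $N^u\le\tau\le N^2-N^u$ and $|z|\le N^3$.
\end{lemma}

\begin{proof}
Since $k_j+3\ell_j\le k_{j+1}$, different scales use disjoint time intervals. A given point therefore fails with probability at most $2^J(4N^{-\delta/2})^{J/2}=O(N^{-12})$. There are $O(N^8)$ points.
\end{proof}

\subsection{Proof of Proposition~\ref{p.var}}\label{s.var}
Write $F=F_T(0)$. Lemma~\ref{l.apriori}(d) gives $\Var[F]\le N^{2\chi(v)+o(1)}$. We will show that for $a>0$ with $u=u(a)<v$,
\begin{equation}\label{e.wa}
\liminf\frac{\log\Var[F]}{\log N}\ge2a+v-u-\big(\xi(v)-\xi(u)\big)-\big(\xi(v)\wedge\lambda-\xi(u)\big)_+ .
\end{equation}

Let $w_0=N^{\xi(u_0)}$ and $\bar w=N^{\xi(v)+\eta}$. We index events by $\iota=(\tau,j,p,q)$, where $\tau\in3\lceil N^u\rceil\Z\cap[T/4,T/2]$, $p=(t_1,z)$ and $q=(t_2,z')$. The point $z$ runs over a $w_0$-net of $\{|z_1|\le\bar w,\ |z_2|\le\bar w\wedge L\}$, and $z'-z$ runs over a $w_0$-net of the ball of radius $w$. Let $B_\iota=B(p,q)$ with $M=4$, and let $S=\sum_\iota\1_{B_\iota}$. Two of these events are independent unless they have the same $\tau$ and their points $z$ are within $4w$ on the cylinder. Hence
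\begin{equation}\label{e.varS}
\Var[S]\le N^{v-u+C\eta}\,\frac{\bar w}{w_0}\Big(1+\frac{\bar w\wedge L}{w_0}\Big).
\end{equation}

Let $F_\iota^*$ be the maximum of
\[
H((0,0),p)+m_\ell+4\rho^2/\ell-|z-z'|^2/2\ell+H(q,(T,y))-\log^2N
\]
over $|y|\le\bar w$ and over the periodic translates of the pair $(p,q)$ that lie within $3\bar w$ of the time axis. This variable does not depend on the noise in $[t_1,t_2]$. Given the remaining noise, $F\vee F_\iota^*$ and $\1_{B_\iota}$ are nondecreasing functions of the noise in $[t_1,t_2]$, because $\varphi\ge0$. They are positively correlated by Harris' inequality. On $B_\iota$ we have $F\ge F_\iota^*$ by Lemma~\ref{l.basic}(a), outside a negligible event. Writing $F=F\vee F_\iota^*-(F_\iota^*-F)_+$, we obtain
\[
\Cov[F,\1_{B_\iota}]\ge\Pb[B_\iota]\,\E[(F_\iota^*-F)_+]-\text{negligible}.
\]

Now fix $\tau$ and take a typical free path $X$. By Lemma~\ref{l.scales}, with probability $1-o(1)$ some scale $j$ is good at $(\tau,X_\tau)$. Choose $\iota$ so that a translate of $(p,q)$ is within $2w_0$ of $(X_{t_1},X_{t_2})$. The mean velocities of $X$ on $[0,t_1]$, $[t_1,t_2]$ and $[t_2,T]$ are $\prec N^{\xi(u_0)-u_0}$. So replacing $(X_{t_1},X_{t_2})$ by this translate changes the three kinetic terms by $\prec N^{a_0}$. By Lemma~\ref{l.apriori}(c), the two outer values of $\Lambda$ also change by $\prec N^{a_0}$. Since $\Lambda(X_{t_1},X_{t_2})\le m_\ell+2A$, we find $F_\iota^*\ge F+A$. Summing over $\tau$,
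\[
\Cov[F,S]\ge N^{v-u+a-C\delta}.
\]
We combine this with \eqref{e.varS} and $\Var[F]\ge\Cov[F,S]^2/\Var[S]$. Letting $\delta\to0$ proves \eqref{e.wa}.

The right side of \eqref{e.wa} is at least $3a-\chi(v)$. If $\chi(v)>0$, letting $a\uparrow\chi(v)$ gives the first assertion. If $\chi(v)=0$, the upper bound already gives it.

For the second assertion, suppose that $v>u_L$ and $\chi(v)=\chi(u_L)=:a$. If $a>0$, the right side of \eqref{e.wa} equals $2a+\xi(v)-\lambda>2\chi(v)$, a contradiction. If $a=0$, we project $F$ onto the first Wiener chaos. The Malliavin derivative of $F$ at $(t,y)$ is $\beta$ times the polymer average of $\varphi(X_t-y)$. At each time, its expectation has mass at least $\beta/2$ on a set of area $N^{\xi(v)+\lambda+o(1)}$. Since $\xi(v)=v/2$, the Cauchy--Schwarz inequality gives $\Var[F]\ge N^{\xi(v)-\lambda-o(1)}$, again a contradiction. \qed

\section{Cutting the noise and the upper bound}

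From here until Section~\ref{s.end} we use crossover units.

\subsection{The level function}
For $q=(n,z)$ with $n\ge1$, let $H_x(q)$ be the free energy from $(0,xe_1)$ to $q$ on the cylinder. It is the rescaled logarithm of the sum of $Z(\cdot,q)$ over the periodic copies of the source. The \emph{polymer from $x$ to $q$} is the corresponding mixture of polymers. Very distant copies carry negligible weight, by the confinement estimate in Appendix~\ref{s.aux}. Comparison with the nearest copy shows that the transverse displacement of a typical path is $\prec N^{\xi(u)}$ when $n\le N^u$.

Lemma~\ref{l.basic} gives, with $K=N^{o(1)}$,
\begin{equation}\label{e.source}
\begin{gathered}
H_x(p)+H(p,q)\le H_x(q)+K,\qquad H_x(T,z)\le F_T(x)+K,\\
H_x(X_k)\le H_x(X_j)+H(X_j,X_k)+K .
\end{gathered}
\end{equation}
The last inequality holds for $j<k$ along typical paths from $x$. By Lemma~\ref{l.apriori}(b), over a time $n\ge1$ such a path deviates from its mean motion by $\prec n^{3/4}$.

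Fix $x>0$, write $\Gamma=\Gamma_x$, and define the \emph{level} of a point by
\[
g(q)=H_x(q)-H_0(q).
\]

\begin{lemma}\label{l.level}
The following hold on an overwhelming event, with $K=N^{o(1)}$. In (a) and (b) we assume $x,z_1,z_1'\prec n$.
\begin{enumerate}
\item[(a)] $|H_x(n,z)-H_x(n,z')|\le K(1+|z_1-z_1'|)$ and $|H_x(n+1,z)-H_x(n,z)-m_1|\le K$. The same holds for $H_0$.
\item[(b)] If $z_1\le z_1'$, then $g(n,z)\le g(n,z')+K$.
\item[(c)] Up to an error $K$, the level is nondecreasing along typical paths from $0$ and nonincreasing along typical paths from $x$. For typical free paths $X$ from $0$ and $X'$ from $x$,
\[
g(X_n)-K\le\Gamma\le g(X'_n)+K .
\]
\item[(d)] Let $n=N^{u+o(1)}\le T$ and $x\le N^{\xi(u)}$. Then $\Gamma$ and $g(X_n)$ lie in an interval $I_n$ which does not depend on $T$ and satisfies $\E|I_n|\le N^{o(1)}(1+xN^{\xi(u)-u})$.
\end{enumerate}
\end{lemma}

\begin{proof}
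(a) By periodicity we may assume $z_2-z_2'\prec1$. We move the endpoint of a typical path in steps of unit length and apply Lemma~\ref{l.apriori}(c) with $u=0$. Each step changes the kinetic term by $\prec1$. The second estimate follows from the first and \eqref{e.source}, since the last step of a typical path has length $\prec1$.

(b) Take typical paths $X$ from $0$ to $(n,z')$ and $Y$ from $x$ to $(n,z)$. Their abscissae change order, so they differ by $\prec1$ at some integer time $k\ge1$. Both paths have speed $\prec1$, so $x\prec k$ and (a) applies at time $k$. We exchange the initial parts of the two paths at that time. By (a) and \eqref{e.source},
\[
H_0(n,z)+H_x(n,z')\ge H_0(n,z')+H_x(n,z)-N^{o(1)} .
\]

(c) This follows by subtracting the inequalities in \eqref{e.source} for the two sources, and using $H_0(X_T)\ge F_T(0)-K$ and $H_x(X_T')\ge F_T(x)-K$.

(d) Both $X_n$ and $X_n'$ have abscissa in $[-b,b]$, for some deterministic $b=N^{\xi(u)+o(1)}$. By (b) and (c), we can take $I_n=[g(n,-be_1)-2K,\ g(n,be_1)+2K]$. Shear invariance gives $\E[g(n,be_1)-g(n,-be_1)]=2bx/n$.
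\end{proof}

We now fix $K=N^{o(1)}$, $K\ge\log^2N$, so that \eqref{e.source} holds and the lemma holds for $x,|z_1|,|z_1'|\le3n$. We also require that typical paths of mean speed at most $3$ move by less than $K-2$ in a unit of time.

The two constructions below use a white noise $W'$ independent of $W$. On each interval $[n,n+1]$, they build a noise $\tilde W$ from translates of disjoint pieces of $W$ and $W'$. The pieces are chosen from finitely many possibilities, using only $c$ and the values of $W$ before time $n$. By conditioning on the past, \emph{$\tilde W$ is a white noise for each fixed $c$}. All earlier estimates thus apply to it, and we mark its functionals with a tilde. A path that stays at distance at least one from the boundary of its piece has the same weight as its translate in $\tilde W$. We call such a path \emph{preserved}.

We will always have $x\ge N^\eps$ for some $\eps>0$. A typical path with polynomially small mean velocity then moves by less than $x/4$ up to time $\lceil x\rceil$.

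\subsection{Removing a column}

\begin{lemma}\label{l.remove}
For integers $N^\eps\le x\le T$,
\[
\Psi_x(c)-\Psi_{x-1}(c)\le CK^2\,\Pb[|\Gamma_x-c|\le CK^2]+\text{negligible}.
\]
\end{lemma}

\begin{proof}
For $n<x$, let $U_n=(-\infty,x/2]$. For $n\ge x$, let $S_n$ be the set of lattice points with $g(n,z)\le c-n/T$, and let $U_n\subset\R$ be the $K$-neighborhood of their abscissae. During $[n,n+1]$, set
\[
\dot{\tilde W}(t,z)=\begin{cases}\dot W(t,z),&z_1\in U_n,\\ \dot W(t,z+e_1),&z_1\notin U_n,\ z_1+1\notin U_n,\\ \dot W'(t,z),&\text{otherwise}.\end{cases}
\]
Let $\tilde\M_c=\max\{\tilde F_T(0),\tilde F_T(x-1)-c\}$, whose mean is $\Psi_{x-1}(c)$.

If $\Gamma\le c-CK^2$, typical free paths from $0$ lie in $S_n$ for all $n\ge x$, by Lemma~\ref{l.level}(c). If $\Gamma\ge c+CK^2$, typical free paths from $x$ stay farther than $3K$ from $S_n$ in abscissa, by parts (a) and (c). In both cases the typical paths of the winner are preserved, so $\tilde\M_c\ge\M_c$ up to a negligible error. For the remaining values of $\Gamma$, it is enough to prove
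\begin{equation}\label{e.fall}
\tilde F_T(0)\ge F_T(0)-CK^2
\end{equation}
on an overwhelming event.

First let $z\in S_n$ with $z_1\prec n^{3/4}$. Under the polymer from $0$ to $(n,z)$, the ratio of partition functions $\exp(h_*g(X_k))$ is a martingale in reversed time, by the Chapman--Kolmogorov identity. By Doob's inequality, with probability at least $1/3T$ we have $g(X_k)\le g(n,z)+1/2T$ for all $1\le k\le n$. A typical path with this property lies in $S_k$ for $x\le k<n$, and is preserved. Therefore
\[
\tilde H_0(n,z)\ge H_0(n,z)-K .
\]
Applying Lemma~\ref{l.level}(a) to both noises, we deduce
\begin{equation}\label{e.restart}
\tilde H_0(n+1,z'-e_1)\ge H_0(n+1,z')-CK^2\qquad\text{if }|z_1'-z_1|\le4K .
\end{equation}
This inequality also holds for $n=x-1$ and all $z_1'\prec x^{3/4}$, since typical paths from $0$ to $(x,z')$ are preserved.

Now sort the typical free paths from $0$ by the last $n\in[x,T-1]$ at which their abscissa is within $3K$ of $S_n$, with $n=x-1$ if there is none. After time $n+1$, such a path is preserved with a shift by $-e_1$. The total weight of the initial parts, up to time $n+1$, is bounded by \eqref{e.restart}. Integrating over $z'$ and summing over the at most $T$ values of $n$ gives \eqref{e.fall}.
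\end{proof}

\subsection{Proof of Proposition~\ref{p.upper}}
By \eqref{e.id} and Lemma~\ref{l.remove}, for even $\nu$ and integers $N^\eps\le x\le T$,
\[
\E[\Gamma_x^\nu]-\E[\Gamma_{x-1}^\nu]\le C_\nu K^4\,\E[(|\Gamma_x|+K^2)^{\nu-2}].
\]
Lemma~\ref{l.apriori}(d) with $u=0$ handles $x\le N^\eps$ and the rounding of $x$. Induction on $\nu$, followed by $\eps\to0$, gives $\E[\Gamma_x^\nu]\le N^{o(1)}x^{\nu/2}$. Hence $\Gamma_x\prec\sqrt x$.

Let $T=\lfloor N^v\rfloor$ with $v>0$. Let $b\in[0,v/2]$ be the least exponent such that $F_T(0)$ deviates from its median by $\prec N^b$. By the Cameron--Martin formula, the polymer average of $\exp(h_*\vartheta X_n\cdot e_1)$ equals
\[
\exp\big(h_*[\vartheta^2n/2+F_T^{\vartheta,n}(0)-F_T(0)]\big),
\]
where $F^{\vartheta,n}$ is computed in the white noise $\dot W(t,z+\vartheta(t\wedge n)e_1)$. Taking $\vartheta=\pm N^{(b-v)/2}$ shows that, outside negligible polymer mass, the abscissa of the path is $\prec N^{(v+b)/2}$ at all times.

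Let $x=N^{(v+b)/2+\eps}$, and restrict the paths from $0$ and from $x$ to strips of half-width $x/3$. On an overwhelming event, $F_T(0)$ and $F_T(x)$ are then within $1$ of two independent, identically distributed variables. By symmetrization, the deviation of $F_T(0)$ from its median is $\prec\sqrt x$. Thus $b\le(v+b)/4$, that is, $b\le v/3$. Proposition~\ref{p.var} gives $\chi(v)\le b$. \qed

\section{The lower bound}

We take $a,u,\gamma,T$ as in Proposition~\ref{p.lower}, and $\delta$ much smaller than $\gamma$. We use the objects of Section~\ref{s.good}, expressed in crossover units, with $a_0>0$ and with each $k_j$ an integer in these units. Fix $w\le x\le N^{\xi(u+\gamma)}$. Since $\gamma\le u/10$, we have $x\le N^{0.9u}$.

\subsection{Inserting a strip}
For $n<x$, let $b_n=x/2$. For $n\ge x$, let
\[
b_n=K+\max\big(\{z_1:\ z\text{ in the lattice},\ |z_1|\le2n,\ g(n,z)\le c\}\cup\{-2n\}\big).
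\]
For $n\ge x$ and lattice points with $-n\le z_1\le2n$, Lemma~\ref{l.level}(a,b) gives
\begin{equation}\label{e.sides}
g(n,z)\le c\ \Rightarrow\ z_1\le b_n-K,\qquad g(n,z)\ge c+CK^2\ \Rightarrow\ z_1\ge b_n+K .
\end{equation}
During $[n,n+1]$, set
\[
\dot{\tilde W}(t,z)=\begin{cases}\dot W(t,z),&z_1<b_n,\\ \dot W'(t,z),&b_n\le z_1<b_n+w,\\ \dot W(t,z-we_1),&z_1\ge b_n+w.\end{cases}
\]
Let $\tilde\M_c=\max\{\tilde F_T(0),\tilde F_T(x+w)-c\}$. By \eqref{e.id},
\begin{equation}\label{e.balance}
D_T(x+w)-D_T(x)=2\int_{|c|\le N^2}\E[\tilde\M_c-\M_c]\,dc+\text{negligible}.
\end{equation}

\begin{lemma}\label{l.loss}
$\displaystyle\int_{|c|\le N^2}\E[(\M_c-\tilde\M_c)_+]\,dc\le N^{7a/5+o(1)}$.
\end{lemma}

\begin{proof}
If $|\Gamma-c|\ge CK^2$, the typical paths of the winner are preserved, by Lemma~\ref{l.level}(c) and \eqref{e.sides}. The loss is then negligible. The other values of $c$ have measure at most $2CK^2$. For them, the loss is at most $|F_T(0)-\tilde F_T(0)|+CK^2\prec N^{\chi(u+4\gamma)}$. Finally, $\chi(u+4\gamma)\le a+2\gamma\le7a/5$.
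\end{proof}

\subsection{The gain}
Let $\mu=N^{a_0}$, and note that $\mu\le A_j$ for every $j$.

\begin{lemma}\label{l.gain}
$\displaystyle\int_{|c|\le N^2}\Pb[\tilde\M_c\ge\M_c+\mu]\,dc\ge\mu N^{-C\delta}$, with $C$ an absolute constant.
\end{lemma}

\begin{proof}
We work on the overwhelming events of the previous lemmas, for both $W$ and $\tilde W$. There are five steps.

\smallskip
(i) \emph{The crossing time.} Let $X$ be the geodesic of a typical free path from $0$, selected as a function of $W$. Define $v$ by $x=N^{\xi(v)}$, so that $u+4\eta/3-o(1)\le v\le u+\gamma$. Let $n_-$ and $n_+$ be the multiples of $k_1$ nearest to $N^{v-\eta/3}$ and $T/2$.

We have $|X_{n_-}|=o(x)$. So $g(X_{n_-})$ equals $-(1+o(1))x^2/2n_-$ up to an error $\prec N^{\chi(v)}$. Since $x^2/n_-$ has order $N^{\chi(v)+\eta/3}$ and $|\Gamma|+\mu\prec N^{\chi(v)}$, it follows that
\[
g(X_{n_-})<\Gamma-\mu .
\]
Next, $\xi(u+\gamma)+\xi(u+4\gamma)-u-4\gamma\le a-\gamma/4<a_0$. By Lemma~\ref{l.level}(d) and Markov's inequality, with probability $1-o(1)$,
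\[
g(X_{n_+})>\Gamma-\mu/2 .
\]

On this event, call $c\in[\Gamma-\mu,\Gamma-\mu/2]$ \emph{admissible} if it is farther than $K^3$ from $g(X_n)$ for every positive multiple $n\le T$ of $k_1$. There are at most $N^{4\gamma+\eta+o(1)}$ such times, and $4\gamma\le4a/5$. So the admissible values have measure at least $\mu/4$.

For admissible $c$, let $\tau\le n_+$ be the first multiple of $k_1$ after $n_-$ with $g(X_\tau)>c$. Then
\begin{equation}\label{e.cross}
g(X_\tau)\ge c+K^3,\qquad g(X_n)\le c\quad\text{for }1\le n\le\tau-k_1 .
\end{equation}

\smallskip
(ii) \emph{A preserved path through the crossing point.} Let $Y$ be the geodesic of a typical path from $x$ to $X_\tau$, selected as a function of $(W,c)$, and set $Y_n=X_n$ for $n\ge\tau$. By \eqref{e.cross},
\begin{equation}\label{e.near}
H_x(X_\tau)+H(X_\tau,X_T)\ge c+F_T(0)-CK\ge F_T(x)-\mu-CK .
\end{equation}
Since $x/\tau\le N^{\xi(u)-u+o(1)}$, the mean velocity of $Y$ on $[0,\tau]$ is $\prec N^{\xi(u)-u}$. Lemma~\ref{l.apriori} then gives
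\begin{equation}\label{e.window}
|X_n-X_\tau|+|Y_n-X_\tau|\prec N^{\xi(u)}\qquad\text{for }|n-\tau|\le N^u .
\end{equation}

By Lemma~\ref{l.level}(c), the level is at least $c+K^3-CK$ along $Y$ up to time $\tau$, and along typical paths from $x$ to any $Y_n$ with $N^u\le n\le\tau$. The same holds at any point $q$ of a typical path from $X_\tau$ to $X_T$. Indeed, \eqref{e.source} and the geodesic property give
\[
H_0(q)\le H_0(X_T)-H(q,X_T)+K\le H_0(X_\tau)+H(X_\tau,q)+CK,
\]
whereas $H_x(q)\ge H_x(X_\tau)+H(X_\tau,q)-K$. All these paths have polynomially small mean velocity, so \eqref{e.sides} shows that they are preserved. Writing $p^+$ for $p$ shifted by $we_1$, we get, for $N^u\le n\le\tau$,
\begin{equation}\label{e.kept}
\tilde H_{x+w}(Y_n^+)\ge H_x(Y_n)-1,\qquad \tilde H(X_\tau^+,X_T^+)\ge H(X_\tau,X_T)-1 .
\end{equation}

\smallskip
(iii) \emph{At a good scale the two paths are close.} Suppose that $j$ is good at $(\tau,X_\tau)$ for $W$, and use the times \eqref{e.times}. In this step and the next, all constants are absolute. By \eqref{e.window}, the bounds \eqref{e.good} apply to all points that occur.

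By \eqref{e.near}, replacing $Y_{t_1},\dots,Y_{t_4}$ by the points on the chord from $Y_{t_0}$ to $Y_{t_5}$ increases $\sum_{i=0}^4H(Y_{t_i},Y_{t_{i+1}})$ by at most $\mu+CK$. Each of the five values of $\Lambda$ changes by at most $4A$. So the kinetic energy of $(Y_{t_i})_{0\le i\le5}$ exceeds that of its chord by at most $CA$. Hence these points lie within $C\sqrt{\ell A}$ of the chord. The same holds for $X$.

The two paths agree at $t_4$ and $t_5$, so their chords are within $C\sqrt{\ell A}$ of each other on $[t_0,t_5]$. Let $\pi$ be the chord of $Y$.

At the times in $t_1+k\Z$ between $t_1$ and $t_2$, the geodesic property and \eqref{e.good} show that $X$ is within $C\sqrt{\ell A}$ of the segment $X_{t_1}X_{t_2}$. Between two such times, $X$ moves by $\prec N^{\xi(u_{j-1})}$, which is $o(\sqrt{\ell A})$. Thus $|X_n-\pi(n)|\le C_1\sqrt{\ell A}$ on $[t_1,t_2]$. By \eqref{e.sides}, the cut lies between $X$ and $Y$ during this interval. Together with \eqref{e.window}, this gives
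\begin{equation}\label{e.cut}
\pi_1(n)-C_1\sqrt{\ell A}\le b_n\le\pi_1(n)+o(w),\qquad t_1\le n\le t_2 .
\end{equation}

\smallskip
(iv) \emph{The detour.} Let $\rho$ be given by Lemma~\ref{l.block}(c), with $M$ to be chosen. Let $p$ and $q$ be the points at times $t_1$ and $t_2$ on the line
\[
\pi+\big(w-(C_1+2)\rho\big)e_1 .
\]
Since $\sqrt{\ell A}\le\rho=o(w)$, \eqref{e.cut} shows that the tube of radius $\rho+1$ around $pq$ lies inside the inserted strip. Let $B_j$ be the event $B(p,q)$ for the noise $W'$. Let $G_j$ be the event that the blocks $[t_0,t_1]$ and $[t_2,t_3]$, with center $X_\tau^+$, are good for $\tilde W$.

We compare two chains at the times $t_0,t_1,t_2,t_3,\tau$:
\[
Y_{t_0}^+,\ p,\ q,\ Y_{t_3}^+,\ X_\tau^+\quad\text{in }\tilde W,\qquad\text{and}\qquad Y_{t_0},\ Y_{t_1},\ Y_{t_2},\ Y_{t_3},\ X_\tau\quad\text{in }W.
\]
Up to the shift, they agree at $t_0$, $t_3$ and $\tau$, and both are within $C\rho$ of $\pi$ at $t_0,\dots,t_3$. So their kinetic energies differ by at most $C\rho^2/\ell$. On $B_j\cap G_j$, the first chain gains at least $M\rho^2/\ell-2A$ in $\Lambda$ on $[t_1,t_2]$, and loses at most $4A$ on each other piece.

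Since $\rho^2/\ell\ge A$, we can fix an absolute $M$ for which the net gain is at least $3A$. With \eqref{e.near} and \eqref{e.kept}, this yields
\[
\tilde F_T(x+w)\ge F_T(x)+3A-\mu-CK\ge F_T(x)+\mu .
\]
As $c<\Gamma$, we have $\M_c=F_T(x)-c$, and so $\tilde\M_c\ge\M_c+\mu$.

\smallskip
(v) \emph{The probability.} Let $E_j$ be the event that $c$ is admissible, that $j$ is good at $(\tau,X_\tau)$ for $W$, and that $G_j$ occurs. Given $W$, the cut, the time $\tau$ and the points $p,q$ are fixed. The event $B_j$ then depends only on $W'$ during $[t_1,t_2]$, while $E_j$ depends on $W'$ at other times. Therefore
\[
\Pb[E_j\cap B_j]\ge N^{-C_M\delta}\,\Pb[E_j].
\]
We apply Lemma~\ref{l.scales} to both $W$ and $\tilde W$. It covers all points at once, so it applies at the random points $(\tau,X_\tau)$ and $(\tau,X_\tau^+)$. Some scale is thus good for both noises, and
\[
\sum_j\Pb[E_j]\ge\Pb[c\text{ is admissible}]-O(N^{-4}).
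\]
By step (i), the integral of the right side over $|c|\le N^2$ is at least $\mu/5$. Since $\Pb[\bigcup_j(E_j\cap B_j)]\ge J^{-1}\sum_j\Pb[E_j\cap B_j]$, the lemma follows.
\end{proof}

\subsection{Proof of Proposition~\ref{p.lower}}
By \eqref{e.balance} and Lemmas~\ref{l.loss} and \ref{l.gain},
\[
D_T(x+w)-D_T(x)\ge2N^{2a_0-C\delta}-N^{7a/5+o(1)} .
\]
Since $a_0\ge a-\eta$, the first term dominates when $\delta$ is small. \qed

\subsection{Proof of Theorem~\ref{t.main}}\label{s.end}
\emph{The profile after the crossover.} Suppose that $u_L<1$, and keep crossover units. We sum Proposition~\ref{p.lower} over $x=w,2w,\dots$ up to $N^{\xi(u+\gamma)}$, and bound the final value of $D_T$ by Lemma~\ref{l.apriori}(d). Letting $\delta\to0$ gives
\[
2\chi(u+\gamma)\ge2a+\xi(u+\gamma)-\xi(u),\qquad\text{that is,}\qquad\chi(u+\gamma)\ge a+\gamma/3 .
\]
With $\gamma=a/5$, this says that $u(a)-3a$ does not increase when $a$ is replaced by $16a/15$. By Proposition~\ref{p.var}, $u(a)\to0$ as $a\downarrow0$.

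Let $0<v\le1-u_L$. We iterate from $a=(15/16)^iv/3$ up to $a=v/3$. For large $i$, the condition $u+4\gamma<2-u_L$ holds at every step. Letting $i\to\infty$ gives $u(v/3)\le v$. Together with Proposition~\ref{p.upper}, this shows $\chi(v)=v/3$. In the original units,
\begin{equation}\label{e.profile}
\chi(u)=\chi(u_L)+\tfrac13(u-u_L),\qquad u_L\le u\le1 .
\end{equation}

\smallskip
\emph{Proof of (i).} We use the original units. Let $\chi^\infty,\xi^\infty$ be the profiles of the planar equation, along a common subsequence. Suppose that $\xi(u)<\lambda$ and $\xi^\infty(u)<\lambda$. For $k\le N^u$, typical paths for $\Lambda_k$ then stay within $L/4$ of the origin in both models, and the weight of such paths has the same law in both. So $\chi(u)=\chi^\infty(u)$. By continuity, the two profiles agree on $[0,u_L]$.

Proposition~\ref{p.var}, applied in the plane, gives $T\sigma_\infty(T)=N^{2\xi^\infty(u)+o(1)}$ for $T=N^{u+o(1)}$. Since $\xi^\infty$ is strictly increasing,
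\[
N\wedge t_L=N^{1\wedge u_L+o(1)},\qquad \sigma_\infty(N\wedge t_L)=N^{\chi(1\wedge u_L)+o(1)} .
\]
Also $\sigma_L(N)=N^{\chi(1)+o(1)}$, so (i) follows from \eqref{e.profile}.

\smallskip
\emph{Proof of (ii).} Now $u_L\le1$. Let $v=1-u_L$, and let $D$ denote $D_T$ at the final time of the theorem. We may assume that $x=N^{\alpha+o(1)}$ in crossover units, with $0\le\alpha\le2v/3$. Rounding the final time to an integer in these units changes $\Gamma_x$ by $\prec1$. The upper bound follows from Proposition~\ref{p.upper}, or from (i) if $v=0$.

For the lower bound, first let $0<\alpha<2v/3$. Take $\delta\ll\eps\ll\gamma\ll1$, and set $u=3\alpha/2-\eps$ and $T_0=\lfloor N^{u+4\gamma}\rfloor$. Proposition~\ref{p.lower}, applied at $x-w$, gives $D_{T_0}(x)\ge N^{\alpha-\eps}$. By Lemma~\ref{l.level}(d) with $n=T_0$, the increments at time $T_0$ and at the final time differ by at most $N^{\alpha/2-\gamma}$ in $L^1$. Both are $\prec N^{\alpha/2}$. Hence $D(x)\ge N^{\alpha-\eps}-N^{\alpha-\gamma+o(1)}$, as required.

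The two endpoints follow from $D(kx)\le k^2D(x)$, valid for all integers $k\ge1$. If $\alpha=0<v$, we take $k=\lceil N^\eps\rceil$ and use the previous case. If $\alpha=2v/3$, the same $k$ makes $kx$ larger than the range of typical paths. Up to a negligible error in $L^2$, the two free energies are then independent, so $D(kx)$ is twice the variance computed in (i). Letting $\eps\to0$ completes the proof. \qed

\appendix
\section{Auxiliary lemmas}\label{s.aux}

\begin{proof}[Proof of Lemma~\ref{l.basic}]
(a) Write $\Lambda(p,q)=\log\E_B[e^{G}]-\log2\pi k$, where $G$ is the exponent in the Feynman--Kac formula along the segment $pq$ plus a centered bridge. Let $\bar G,\bar\Lambda$ correspond to endpoints moved by at most $d\le1$. For each bridge, $\bar G-G$ is a centered Gaussian variable of variance at most $Ckd^2$. By convexity,
\[
\bar\Lambda-\Lambda\le d\big(\log\E_B[e^{G+(\bar G-G)/d}]-\log\E_B[e^G]\big).
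\]
By Jensen's inequality and Gaussian concentration, both logarithms have $L^\nu$ norm at most $C_\nu k$. Exchanging the roles of $G$ and $\bar G$ gives $\|\bar\Lambda-\Lambda\|_\nu\le C_\nu kd$.

Kolmogorov's criterion and a union bound now show that, on an overwhelming event, $\Lambda$ is $\frac12$-H\"older with constant $N^3$ on every unit cube of our window. This proves the first claim. The two inequalities follow by integrating over a ball of radius $N^{-100}$. The same estimate reduces uniform bounds on $\Lambda$ to bounds at polynomially many points.

(b) After division by the Gaussian prefactor, the expected weight of the paths that leave $\{|z|\le N^5\}$ is at most $e^{-N^7}$. The total weight is at least $e^{-N^3}$ on an overwhelming event. This proves confinement.

Next, let $\E'$ denote the polymer expectation with the noise in $[n,n+1]$ removed, and let $G_n$ be the part of the exponent that comes from this interval. Under $\E'$, the path in this interval is a Brownian bridge given its endpoints. Let $E$ be the event that it deviates from its chord by more than $\log^2N$. Then $\E'[e^{G_n}\1_E]$ has mean at most $Ce^{-c\log^4N}$. On an overwhelming event, $\E'[e^{G_n}]\ge e^{\E'[G_n]}\ge e^{-\log^2N}$. So $E$ has negligible polymer mass.

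Finally, for the polymer from $p$ to $q$, the logarithm of the joint density of $(X_i,X_j,X_k)$ is
\[
H(p,X_i)+H(X_i,X_j)+H(X_j,X_k)+H(X_k,q)-H(p,q).
\]
By confinement, it is at least $-\frac12\log^2N$ outside negligible mass. Together with \eqref{e.super}, this gives the geodesic inequality. The argument is the same when $i$ or $k$ is an endpoint, and for free polymers. The last claim follows by applying it to the density of $X_T$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l.apriori}]
By Lemma~\ref{l.basic}(a), we have $\Lambda(p,q)-m_k\prec N^{\chi(u)}$ simultaneously for all $p,q$ at time difference $k\le N^u$.

(a) Gaussian concentration gives $\chi(0)=0$, and $\chi$ is nondecreasing by definition. For $k\le N^v$, divide $[0,k]$ into $O(N^{v-u})$ intervals of length at most $N^u$, and resample the noise in one of them. Splitting a geodesic for one noise at the ends of this interval, and using \eqref{e.super} for the other noise, shows that $\Lambda_k$ changes by $\prec N^{\chi(u)}$. The corresponding martingale differences therefore have $L^\nu$ norm at most $N^{\chi(u)+o(1)}$, for each $\nu$. Burkholder's inequality gives $\chi(v)\le\chi(u)+\frac12(v-u)$.

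(b) Let $i<j<k$ with $k-i\le N^{u'}$, and let $q$ be the point at time $j$ on the chord $X_iX_k$. By \eqref{e.super} and the geodesic property,
\[
H(X_i,q)+H(q,X_k)\le H(X_i,X_j)+H(X_j,X_k)+2\log^2N .
\]
The medians cancel, so $|X_j-q|^2/(k-i)\prec N^{\chi(u')}$. That is, $X_j-q\prec N^{\xi(u')}$. This proves the claim if the whole duration is at most $N^u$.

Otherwise, embed the given time interval in one of length about $N^u$, and keep doubling until the whole duration is reached. At length $N^{u'}$, the mean velocity changes by $\prec N^{\xi(u')-u'}\le N^{\xi(u)-u}$. There are $O(\log N)$ steps, and the claim follows.

(c) For durations at most $N^u$, this is the definition of $\chi$. Otherwise, by shear invariance and time reversal, it suffices to move $p$ to $\bar p$ when $p$ and $q$ lie on the time axis. By (b), a geodesic from $p$ or $\bar p$ to $q$ is at distance $\prec N^{\xi(u)}$ from the axis after time $\lfloor N^u\rfloor$. Reaching that point from the other starting point changes $H$ by $\prec N^{\chi(u)}$. The kinetic term of $(\bar p,q)$ is at most $N^{\chi(u)}$, so \eqref{e.super} gives the claim.

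(d) By Lemma~\ref{l.basic}, $F_T(x)$ is within $\log^2N$ of $\max_zH((0,xe_1),(T,z))$. This gives the first claim, and also $X_T-X_0\prec N^{\xi(v)}$. The second claim then follows from (b), because $\xi(v)-v\le\xi(u)-u$. For the third, we move the starting point of a typical free path by $x$. By (c), this changes $\Lambda$ by $\prec N^{\chi(u)}$. It changes the kinetic term by $\prec N^{\xi(u)+\xi(v)-v}\le N^{\chi(u)}$.
\end{proof}

\end{document}
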